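\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\d{\mathrm{d}}
\def\E{\mathbf{E}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\P{\mathrm{P}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}

\title{Monotonicity of the Speed and of the Diffusion Constant of Edge Reinforced Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the linearly edge reinforced random walk with initial weight $a$ on every edge. On a supercritical Galton--Watson tree, with or without leaves, we prove that the speed is strictly increasing in $a$ as soon as it is positive. On $\Z^d$, we prove that an invariance principle, possibly degenerate, holds for every $a$, and that the diffusion constant is strictly increasing in $a$ as soon as it is positive. Both results follow from two scaling inequalities valid on every finite graph, which also show that escape probabilities are monotone in $a$.
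\end{abstract}

\section{Introduction}

The linearly edge reinforced random walk (ERRW) of Coppersmith and Diaconis \cite{CD} prefers the edges that it has already used. Take a connected, locally finite, undirected graph with positive initial weights $(a_e)$. If $N_e(n)$ is the number of crossings of $e$, in either direction, up to time $n$, the walk moves according to
\[
\PP(X_{n+1}=y\mid X_0,\dots,X_n)=\frac{a_{X_ny}+N_{X_ny}(n)}{\sum_{z\sim X_n}(a_{X_nz}+N_{X_nz}(n))},\qquad y\sim X_n .
\]
Unless stated otherwise, all initial weights are equal to $a$. Increasing $a$ weakens the reinforcement, and $a=\infty$ corresponds to the simple random walk (SRW). One expects reinforcement to slow the walk down. We prove this on trees and on lattices, over the whole range of $a$.

On a tree, the ERRW is a random walk in Dirichlet environment (RWDE) \cite{Pem}. Away from the root, the parameters are $\alpha_p=(a+1)/2$ towards the parent and $\alpha_c=a/2$ towards each child. Positivity of the speed for $a=1$ on regular trees was established in \cite{Col,Aid}. Qian and Xiao \cite{QX} found a formula for the speed on Galton--Watson trees and a criterion for its positivity. Their formula involves the law of the conductance of the tree, which is not explicit, and it does not show how the speed varies with $a$.

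Let $\mathbb T$ be a Galton--Watson tree with offspring distribution $(p_k)$ of mean $m\in(1,\infty)$, conditioned on survival. Write $|x|$ for the generation of $x$, and $v_{\rm SRW}$ for the speed of SRW on $\mathbb T$.

\begin{theorem}\label{thm-tree}
For every $a>0$, the quantity $v(a):=\liminf_n|X_n|/n$ is almost surely constant, and it is a limit when it is positive. If $a<a'$ and $v(a)>0$, then
\[
v(a)<v(a')<v_{\rm SRW}.
\]
\end{theorem}

So the speed vanishes below a threshold and increases strictly above it. Under a moment condition, the threshold is given by \cite[Theorem 1.1]{QX}. On the binary tree it is $1/4$.

The corresponding question for the bias of a $\lambda$-biased walk was raised by Lyons, Pemantle and Peres \cite{LPP97}; see \cite{BFS} for a coupling approach. That coupling was adapted in \cite{CHK} to once-reinforced walks with a strong drift and a small reinforcement. We do not know of an earlier monotonicity result for the speed of the ERRW. Note that the analogous statement is false for the general $(\alpha_p,\alpha_c)$-walks of \cite{QX}. By the criteria given there, on the binary tree the weights $(15/4,3/2)$ give a positive speed, whereas the doubled weights $(15/2,3)$ give a recurrent walk.

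Our second result concerns the lattice, where the diffusion constant takes the place of the speed.

\begin{theorem}\label{thm-lattice}
For every $d\ge1$ and $a>0$ there is $\sigma(a)\ge0$ such that the ERRW on $\Z^d$ satisfies
\[
(X_{\lfloor nt\rfloor}/\sqrt n)_{t\ge0}\Longrightarrow(\sigma(a)B_t)_{t\ge0},
\]
where $B$ is a standard Brownian motion in $\mathbb R^d$. If $a<a'$ and $\sigma(a)>0$, then
\[
\sigma(a)^2<\sigma(a')^2<1/d .
\]
\end{theorem}

Sabot and Zeng \cite{SZ}, using estimates from \cite{DST}, proved the invariance principle with $\sigma(a)>0$ for $d\ge3$ and $a$ large. Theorem \ref{thm-lattice} then shows that for $d\ge3$ there is a single transition from subdiffusive to diffusive behaviour. We do not locate this transition.

Both theorems rest on a comparison on finite graphs. Consider a finite connected graph with initial weights $a_e=a\alpha_e$, where the $\alpha_e>0$ are arbitrary, and put $\alpha_b:=\sum_{e\ni b}\alpha_e$. Let $\partial$ be a nonempty set of vertices and let $\tau^+$ be the first positive time spent in $\partial$. For $\varphi:\partial\to\mathbb R$, define
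\begin{equation}\label{def-D}
\mathcal D_\varphi(a):=\frac12\sum_{b\in\partial}\alpha_b\,\EE_b\big[(\varphi(X_{\tau^+})-\varphi(b))^2\big].
\end{equation}

\begin{theorem}\label{thm-finite}
The function $a\mapsto\mathcal D_\varphi(a)$ is nondecreasing. So is the probability that the ERRW started at $o$ hits a given set before returning to $o$, and, on an infinite graph, the probability that it never returns to $o$.
\end{theorem}

The closest earlier work is the monotonicity theorem of Poudevigne \cite{Pou}. It implies that the probability of recurrence decreases with the weights, and it compares the ERRW with an electrical network. Such Rayleigh-type monotonicity concerns unnormalized quantities like $a\mathcal D_\varphi(a)$, which increase already for a fixed Markov chain. For the speed one has to remove the factor $a$, and one also has to control the time lost by the walk.

Our main tool is the random potential of Sabot, Tarr\`es and Zeng \cite{STZ,SZ}, which represents the ERRW by stationary random conductances. The speed and the diffusion constant are both ratios of an effective conductance to a mean conductance. We show that, after division by $a$, the numerator increases and the denominator decreases. As in \cite{Pou}, the dependence on one edge is reduced to a two-vertex problem. The new step is to solve this problem exactly and to bound the derivative in each edge weight by the energy carried by that edge. Summing over the edges gives differential inequalities in the overall scale of the weights.

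Section \ref{sec-pre} collects facts about the random potential. Section \ref{sec-comp} contains the scaling inequalities and the proof of Theorem \ref{thm-finite}. In Section \ref{sec-env} we describe the environment seen from the particle. Theorems \ref{thm-tree} and \ref{thm-lattice} are proved in Sections \ref{sec-speed} and \ref{sec-diff}.

\section{Preliminaries}\label{sec-pre}

\subsection{Facts about the VRJP}

Given positive weights $(W_e)$, the vertex reinforced jump process (VRJP) jumps from $x$ to $y$ at rate $W_{xy}L_y$, where $L_y$ is one plus the time already spent at $y$. Let $\P^W_x$ be the law of its sequence of positions, started at $x$, and let $W_x:=\sum_yW_{xy}$.

\begin{fact}[{\cite[Theorem 1]{ST}}]\label{fact-ST}
If the $W_e$ are independent with law $\mathrm{Gamma}(a_e,1)$, the average of $\P_x^W$ is the law $\PP_x$ of the ERRW.
\end{fact}

Size-biasing turns $\mathrm{Gamma}(a_e,1)$ into $\mathrm{Gamma}(a_e+1,1)$, which is the effect of one crossing of $e$. Hence
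\begin{equation}\label{sizebias}
\sum_{y\sim x}\EE\big[W_{xy}\,\P^W_y\big((x,X_0,X_1,\dots)\in\cdot\,\big)\big]=\Big(\sum_{e\ni x}a_e\Big)\PP_x(\cdot).
\end{equation}

A \emph{network} is a finite connected graph with positive weights $W$, whose vertices are split into an interior $V$ and a nonempty boundary $\partial$. Put $\eta_x:=\sum_{b\in\partial}W_{xb}$ for $x\in V$. For $\beta\in\mathbb R^V$, let $H$ be the $V\times V$ matrix with diagonal entries $2\beta_x$ and off-diagonal entries $-W_{xy}$. Consider the measure
\begin{equation}\label{nu}
\nu^{W,\eta}(\d\beta):=\mathbf 1_{\{H>0\}}\Big(\frac2\pi\Big)^{|V|/2}
\exp\Big(-\frac12\langle1,H1\rangle-\frac12\langle\eta,H^{-1}\eta\rangle+\langle\eta,1\rangle\Big)\frac{\d\beta}{\sqrt{\det H}} .
\end{equation}
We write $\E$ for the expectation over $\beta$ when $W$ is fixed, and $\EE$ for the expectation over all the randomness. Set
\[
G:=H^{-1},\qquad \psi:=G\eta\ \text{ on }V,\qquad\psi:=1\ \text{ on }\partial .
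\]
The entries of $G$ are nonnegative, $\psi$ is positive, and $2\beta_x\psi_x=\sum_yW_{xy}\psi_y$ for $x\in V$.

For a partition $V=U\sqcup S$ and $\lambda\in\mathbb R^V$, let
\[
G_U:=(H_{UU})^{-1},\qquad \check H:=H_{SS}-W_{SU}G_UW_{US},\qquad\check\lambda:=\lambda_S+W_{SU}G_U\lambda_U .
\]
Schur's formula gives $G_{SS}=\check H^{-1}=:\check G$ and
\begin{equation}\label{schur}
(G\lambda)_S=\check G\check\lambda,\qquad
\langle\lambda,G\lambda'\rangle=\langle\lambda_U,G_U\lambda'_U\rangle+\langle\check\lambda,\check G\check\lambda'\rangle .
\end{equation}

\begin{fact}[{\cite{STZ,LW}, \cite[Lemma 5]{SZ}}]\label{fact-nu}
The measure \eqref{nu} is a probability measure. The law of $\beta_U$ is $\nu^{W_{UU},\,\eta_U+W_{US}1}$. Given $\beta_U$, the matrix $\check H$ is distributed as $H$ under $\nu^{\check W,\check\eta}$, where $\check W$ is the off-diagonal part of $W_{SS}+W_{SU}G_UW_{US}$.
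\end{fact}

In particular, the law of $\beta_U$ does not depend on the weights of the edges that have no endpoint in $U$.

Take $S=\{x\}$ and $\F^x:=\sigma(\beta_y:y\ne x)$. With $s_x:=1/G(x,x)$ we have
\begin{equation}\label{onevertex}
2\beta_x=s_x+\xi_x,\qquad\psi_x=\check\eta_x/s_x,
\end{equation}
where $\xi_x\ge0$ and $\check\eta_x>0$ are $\F^x$-measurable. Given $\F^x$, the density of $s_x$ is $(2\pi s)^{-1/2}e^{-(s-\check\eta_x)^2/(2s)}$. The conditional means of $s_x$, $s_x^{-1}$ and $s_x^{-2}$ are therefore $1+\check\eta_x$, $\check\eta_x^{-1}$ and $\check\eta_x^{-2}+\check\eta_x^{-3}$. It follows that $\E[\psi_x\mid\F^x]=1$. The marginal law of $\beta_x$ has the same form, with $W_x$ in place of $\check\eta_x$, so $\E[2\beta_x]=1+W_x$.

Define conductances $c_{xy}:=W_{xy}\psi_x\psi_y$ and $c_x:=\sum_yc_{xy}$, and let $\P^c_x$ be the law of the associated Markov chain. For $x\in V$ put
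\begin{equation}\label{def-M}
M_x:=\sum_{y\in V}W_{xy}\E[G(x,y)]=\E[2\beta_xG(x,x)]-1=\E[\xi_x/\check\eta_x].
\end{equation}
Since $c_x=2\beta_x\psi_x^2$, we have $\E[c_x\mid\F^x]=\check\eta_x+\xi_x+\xi_x/\check\eta_x$. Moreover $\E[\check\eta_x+\xi_x]=\E[2\beta_x]-1=W_x$. Thus
\begin{equation}\label{meanc}
\E[c_x]=W_x+M_x .
\end{equation}

The next lemma is a form of the mixture representation of \cite{ST,STZ}. Its last assertion is a version of the isomorphism in \cite{BHS}.

\begin{lemma}\label{lem-rep}
Let $\gamma=(x_0,\dots,x_n)$ be a path with $x_0=x$ and $x_0,\dots,x_{n-1}\in V$. Then $\P_x^W(\gamma)=\E[\psi_x\P^c_x(\gamma)]$, and
\begin{equation}\label{path}
\psi_x\P_x^c(\gamma)=\psi_{x_n}\prod_{i<n}\frac{W_{x_ix_{i+1}}}{2\beta_{x_i}} .
\end{equation}
Under $\P_x^W$, the walk enters $\partial$ through the edge $(y,b)$ with probability $\E[G(x,y)]W_{yb}$.
\end{lemma}

\begin{proof}
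Formula \eqref{path} is immediate. Let $L\ge1$ on $V$, $L=1$ on $\partial$, and $\ell:=L^2-1$. The substitution $H\mapsto\mathrm{diag}(L)H\,\mathrm{diag}(L)$ in \eqref{nu}, together with $\E[\psi_y]=1$, gives
\[
\E\big[\psi_ye^{-\langle\ell,\beta\rangle}\big]=\exp\Big(-\sum_{e=\{k,l\}}W_e(L_kL_l-1)\Big)\prod_{z\ne y}L_z^{-1}.
\]
Run the VRJP with the clock $\sum_z(L_z^2-1)$. The density of following $\gamma$ with prescribed holding times is $\prod_i(W_{x_ix_{i+1}}/2)$ times the right-hand side at $y=x_n$. Indeed, the jump rates integrate to the sum in the exponential, and the factors $L$ produced by the jumps and by the time change telescope.

For the Markov process with rates $W_{yz}\psi_z/(2\psi_y)$, the same density is $\prod_i(W_{x_ix_{i+1}}/2)$ times $\psi_{x_n}e^{-\langle\ell,\beta\rangle}/\psi_x$. This proves the first claim. The last claim follows by summing \eqref{path} over paths, since the Neumann series expresses $G(x,y)$ as the sum over paths from $x$ to $y$ in $V$ of $(2\beta_y)^{-1}\prod_{i<n}W_{x_ix_{i+1}}/(2\beta_{x_i})$.
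\end{proof}

\subsection{Facts about the infinite-volume limit}

Now let the graph be infinite. A finite connected set $\Lambda$, together with its outer boundary and the edges touching $\Lambda$, is a network with interior $\Lambda$. We mark its quantities with a superscript $\Lambda$, set $\psi^\Lambda=1$ outside $\Lambda$, and write $\P^\Lambda$ for the chain with conductances $c^\Lambda$.

\begin{fact}[{\cite[Proposition 1, Theorem 1]{SZ}}]\label{fact-SZ}
There is a unique law for $\beta$ on the whole graph whose marginal on each $\Lambda$ is \eqref{nu}. Along an increasing exhaustion, $G^\Lambda$ increases to an a.s.\ finite limit $G$, and $\psi_x^\Lambda$ is a martingale, with a.s.\ limit $\psi_x$. If $\psi\equiv0$ a.s., the VRJP is recurrent.
\end{fact}

Interlacing two exhaustions shows that $\psi$ does not depend on the exhaustion. The equation $2\beta_x\psi_x=\sum_yW_{xy}\psi_y$ passes to the limit, so either $\psi\equiv0$ or $\psi>0$ everywhere. Define $c$ from $\psi$ as before, and let $M_x$ be the increasing limit of $M_x^\Lambda$. Let $\mathrm{esc}(x)$ be the $\P_x^c$-probability of never returning to $x$. Uniform integrability of $\psi^\Lambda$, which appears in (a) below, was studied by Rapenne \cite{Rap}.

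\begin{lemma}\label{lem-inf}
If $\psi\equiv0$ a.s., then $M_x=\infty$. If $\psi>0$ a.s., then:
\begin{itemize}
\item[(a)] $\psi^\Lambda_x=\E[\psi_x\mid\beta_\Lambda]$ and $\P_x^W=\E[\psi_x\P_x^c]$;
\item[(b)] $\E[c_x]=W_x+M_x$;
\item[(c)] the chain $\P^c$ is transient and $\E[c_x\,\mathrm{esc}(x)]=\E[c_x\,\mathrm{esc}(x)/\psi_x]$.
\end{itemize}
\end{lemma}

\begin{proof}
The variables $s_x^\Lambda$, $\xi^\Lambda_x$ and $\check\eta_x^\Lambda=\psi_x^\Lambda s_x^\Lambda$ converge a.s. Their limits satisfy \eqref{onevertex}, with $s_x>0$ and $\xi_x>0$. If $\psi\equiv0$, then $\check\eta_x=0$, and $M_x=\infty$ by \eqref{def-M} and Fatou's lemma.

Suppose that $\psi>0$, so that $\check\eta_x>0$. By martingale convergence, the conditional density of $s_x$ given $\F^x$ is the same function of $\check\eta_x$ as in finite volume. Thus $\E[\psi_x]=1$, and the martingale $\psi_x^\Lambda$ is closed. Conditioning \eqref{path} on $\beta_\Lambda$ and applying Lemma \ref{lem-rep} completes (a). The computation of \eqref{meanc} is unchanged and gives (b).

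Finally, by \eqref{path}, the mean number of visits to $x$ under $\P_x^c$ is $2\beta_xG(x,x)<\infty$. Hence $c_x\,\mathrm{esc}(x)=\check\eta_x\psi_x$, and both expectations in (c) equal $\E[\check\eta_x]$.
\end{proof}

\section{Comparison of the initial weights}\label{sec-comp}

\subsection{A network with two vertices}

In this subsection $V=\{1,2\}$, $W_{12}=w>0$ and $\eta_1,\eta_2>0$. Put $\kappa:=\eta_1\eta_2/w$ and $Z:=\langle\eta,G\eta\rangle=\eta_1\psi_1+\eta_2\psi_2$. Define
\[
\omega(t):=e^{-(\eta_1+\eta_2)t-\kappa(t+t^2/2)},\qquad g_i:=\int_0^\infty\frac{t^i}{i!}\,\omega(t)\,\d t\quad(i=0,1,2).
\]
Since $\det G=G_{12}/w$, expanding the product $\psi_1\psi_2$ gives
\begin{equation}\label{psipsi}
\psi_1\psi_2=G_{12}Z+\eta_1\eta_2\det G=G_{12}(Z+\kappa).
\end{equation}

\begin{lemma}\label{lem-two}
\begin{itemize}
\item[(a)] $\E[G_{12}]=g_0$ and $\E[G_{12}/(Z+\kappa)]=g_1$.
\item[(b)] $w\,\partial_wg_0=\kappa(g_1+g_2)$ and $\kappa g_2\le g_0/2$.
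\item[(c)] As functions of $w$, $g_0$ is concave and $wg_0$ is convex.
\item[(d)] For $\lambda\in\mathbb R^2$,
\[
\E\langle\lambda,G\lambda\rangle=\frac{\lambda_1^2}{\eta_1}+\frac{\lambda_2^2}{\eta_2}-\frac{g_0}{\eta_1\eta_2}(\eta_2\lambda_1-\eta_1\lambda_2)^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Differentiating the total mass of \eqref{nu} in $\eta_1$ and $\eta_2$ gives $\E[\psi_1\psi_2]=1+\E[G_{12}]$. For $\theta\ge0$, let $r:=\sqrt{1+2\theta}$ and $h(\theta):=\E[G_{12}e^{-\theta Z}]$. By \eqref{nu},
\[
e^{-\theta Z}\nu^{W,\eta}=e^{-(\eta_1+\eta_2)(r-1)}\nu^{W,r\eta},
\]
and replacing $\eta$ by $r\eta$ multiplies $\psi$ by $r$. With \eqref{psipsi}, we get
\[
\kappa h-h'=\E[\psi_1\psi_2e^{-\theta Z}]=r^{-2}\big(e^{-(\eta_1+\eta_2)(r-1)}+h\big).
\]
Equivalently, $(re^{-\kappa\theta}h)'=-r^{-1}e^{-(\eta_1+\eta_2)(r-1)-\kappa\theta}$. Write $r=1+t$, so that $\theta=t+t^2/2$ and $\d\theta=r\,\d t$. Since $h$ is bounded, integration yields
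\[
re^{-\kappa\theta}h(\theta)=\int_t^\infty\omega(t')\,\d t' .
\]
At $\theta=0$ this is $\E[G_{12}]=g_0$. Integrating it in $t$ gives $\E[G_{12}/(Z+\kappa)]=\int_0^\infty e^{-\kappa\theta}h\,\d\theta=g_1$.

(b) The first identity follows from $w\,\partial_w\kappa=-\kappa$. An integration by parts gives
\[
g_0=\int_0^\infty t\,(\eta_1+\eta_2+\kappa+\kappa t)\,\omega(t)\,\d t\ge2\kappa g_2 .
\]

(c) The function $\chi(\theta):=r^{-1}e^{-(\eta_1+\eta_2)(r-1)}$ decreases to $0$ and does not depend on $w$. We have
\[
wg_0=\int_0^\infty\chi(\theta)\,we^{-\eta_1\eta_2\theta/w}\,\d\theta,\qquad
g_0=\int_0^\infty\frac{-\chi'(\theta)}{\eta_1\eta_2}\big(w-we^{-\eta_1\eta_2\theta/w}\big)\,\d\theta .
\]
It remains to note that $w\mapsto we^{-C/w}$ is convex for $C\ge0$.

(d) From $\E[\psi_1]=\E[\psi_2]=1$ we get $\E[G_{11}]=(1-\eta_2g_0)/\eta_1$ and $\E[G_{22}]=(1-\eta_1g_0)/\eta_2$.
\end{proof}

\subsection{Two scaling inequalities}

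We return to a general network. Let $\tau\ge0$ be the hitting time of $\partial$. For $\varphi:\partial\to\mathbb R$, define
\[
\mathcal E_\varphi(W):=\frac12\sum_{b\in\partial}\sum_{y\sim b}W_{by}\,\mathrm E_y^W\big[(\varphi(X_\tau)-\varphi(b))^2\big].
\]
Put $\lambda_x:=\sum_{b\in\partial}W_{xb}\varphi(b)$. By Lemma \ref{lem-rep}, the symmetry of $G$, and $\E[G\eta]=1$,
\begin{equation}\label{energy}
\mathcal E_\varphi(W)=\sum_{\{b,b'\}\subset\partial}W_{bb'}(\varphi(b)-\varphi(b'))^2+\sum_{x\in V,\,b\in\partial}W_{xb}\varphi(b)^2-\E\langle\lambda,G\lambda\rangle .
\end{equation}
The symmetry of $G$ also shows that, for $A\subset\partial$,
\begin{equation}\label{indicator}
\mathcal E_{\mathbf 1_A}(W)=\sum_{b\in A}\sum_{y\sim b}W_{by}\P_y^W(X_\tau\notin A)=\sum_{b\in\partial\setminus A}\sum_{y\sim b}W_{by}\P_y^W(X_\tau\in A).
\end{equation}

\begin{proposition}\label{prop-scale}
In each weight $W_e$ separately, $\mathcal E_\varphi$ is concave and $M_x$ is convex. For $t\ge1$,
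\[
\mathcal E_\varphi(tW)\ge t\,\mathcal E_\varphi(W),\qquad M_x(tW)\le\sqrt t\,M_x(W).
\]
\end{proposition}

\begin{proof}
Edges inside $\partial$ contribute a linear term to $\mathcal E_\varphi$ and nothing to $M_x$, so we ignore them.

\emph{Step 1: reduction to $\eta>0$.} Join every vertex of $V$, with weight $\varepsilon$, to a new boundary vertex at which $\varphi=0$. By \eqref{schur} with $S=\{k\}$, each $\E[G(x,y)]$ is nonincreasing in each $\eta_k$. Together with Fatou's lemma in \eqref{nu}, this shows that $\E[G(x,y)]$ increases to its original value as $\varepsilon\downarrow0$. All the assertions survive this limit, so we assume that $\eta_k>0$ for all $k$.

The expectations $\E[G(x,y)]$ are then finite, because $G(x,y)\le\psi_x/\eta_y$. They are also smooth in the weights. To see this, use the variables $u=\log\psi\in\mathbb R^V$, in which \eqref{nu} has density
\[
(2\pi)^{-|V|/2}\sqrt{\det H}\,\exp\Big(-\sum_{e=\{k,l\}}W_e(\cosh(u_k-u_l)-1)\Big).
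\]
Here $H_{kk}=\sum_lW_{kl}e^{u_l-u_k}$ and $H\ge\mathrm{diag}(\eta/\psi)$, so dominated convergence applies. Write $\partial_e:=\partial/\partial W_e$.

\emph{Step 2: one edge.} Fix a vector $\lambda\in\mathbb R^V$ and let $z:=G\lambda$, extended by $0$ on $\partial$. For $e=\{k,l\}$, set
\[
D_e:=\psi_lz_k-\psi_kz_l,\qquad I_e:=\frac{D_e^2}{\psi_k\psi_l}.
\]
From $H\psi=\eta$ we obtain
\begin{equation}\label{ground}
\langle\lambda,G\lambda\rangle=\langle z,Hz\rangle=\sum_eW_eI_e .
\end{equation}
Let $S:=e\cap V$ and $\F^e:=\sigma(\beta_y:y\notin S)$. The law of the conditioning variables does not depend on $W_e$. We claim that $\E[\langle\lambda,G\lambda\rangle\mid\F^e]$ is convex in $W_e$ and that
\begin{equation}\label{local}
-\partial_e\E[\langle\lambda,G\lambda\rangle\mid\F^e]\ge\E[I_e\mid\F^e].
\end{equation}
By \eqref{schur}, only the term $\langle\check\lambda,\check G\check\lambda\rangle$ matters.

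If $S=\{k\}$, its conditional mean is $\check\lambda_k^2/\check\eta_k$, and $\check\eta_k-W_e$ does not depend on $W_e$. Also $I_e=\check\lambda_k^2/(\check\eta_ks_k)$. Both sides of \eqref{local} thus equal $\check\lambda_k^2/\check\eta_k^2$, and convexity is clear.

If $S=\{k,l\}$, apply Lemma \ref{lem-two} with the parameters $\check\eta_k$, $\check\eta_l$ and $w=\check W_{kl}$. Only $w$ depends on $W_e$, and $\partial_ew=1$. Convexity follows from parts (c) and (d). Put $\Delta:=\check\eta_l\check\lambda_k-\check\eta_k\check\lambda_l$. By parts (b) and (d), the left-hand side of \eqref{local} is $\Delta^2(g_1+g_2)/w^2$. On the other hand,
\begin{equation}\label{De}
D_e=\Delta\det\check G=\Delta\,G(k,l)/w .
\end{equation}
By \eqref{psipsi} and part (a), the right-hand side of \eqref{local} is $\Delta^2g_1/w^2$. The claim is proved.

Here and below, convexity allows us to exchange $\partial_e$ with the expectation over $\F^e$, since the difference quotients are monotone.

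\emph{Step 3: the energy.} Multiply \eqref{local} by $W_e$, take expectations, sum over $e$ and use \eqref{ground}. This gives
\[
-\sum_eW_e\partial_e\E\langle\lambda,G\lambda\rangle\ge\E\langle\lambda,G\lambda\rangle .
\]
So, for a fixed $\lambda$, the quantity $t\,\E\langle\lambda,G\lambda\rangle$ computed with the weights $tW$ is nonincreasing in $t$. In \eqref{energy} the vector $\lambda$ is proportional to $t$. Hence $\mathcal E_\varphi(tW)/t$ is nondecreasing.

Concavity in the weight of an interior edge follows from Step 2. For a boundary edge $e=\{k,b\}$, the vector $\lambda$ of \eqref{energy} also depends on $W_e$. However, $\check\lambda_k$ and $\check\eta_k$ are both affine in $W_e$, so $\check\lambda_k^2/\check\eta_k$ is still convex.

\emph{Step 4: the quantity $M_x$.} Take $\lambda=\delta_x$, and recall that $1+M_x=\E[2\beta_xG(x,x)]$. If $x\notin e$, then $\beta_x$ is $\F^e$-measurable. By Step 2, $M_x$ is convex in $W_e$ and
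\begin{equation}\label{far}
-\partial_eM_x\ge\E[2\beta_xI_e].
\end{equation}
Now let $e=\{x,l\}$, oriented so that $D_e=\psi_lz_x-\psi_xz_l$. Write $2\beta_x=\check H_{xx}+\xi$, where $\xi\ge0$ is $\F^e$-measurable and does not depend on $W_e$. By Step 2, $\E[\xi G(x,x)]$ is convex in $W_e$, with derivative at most $-\E[\xi I_e]$. It remains to treat $\check H_{xx}G(x,x)$.

If $l\in\partial$, this term equals $1$, and $\check H_{xx}I_e=D_e/\psi_x$.

If $l\in V$, it equals $1+wG(x,l)$. Its conditional mean $1+wg_0$ is convex in $w$, with derivative $g_0+\kappa g_1+\kappa g_2$. Here $\Delta=\check\eta_l$ and $\check H_{xx}\psi_x=\check\eta_x+w\psi_l$. So \eqref{psipsi} and \eqref{De} give
\[
\check H_{xx}I_e=\frac{D_e}{\psi_x}\cdot\frac{\kappa+\check\eta_l\psi_l}{Z+\kappa}=\frac{D_e}{\psi_x}-\frac{\kappa\,G(x,l)}{Z+\kappa}.
\]
The last fraction has conditional mean $\kappa g_1$, and $g_0+\kappa g_2\le\frac32g_0$.

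In both cases, $M_x$ is convex in $W_e$ and
\begin{equation}\label{near}
-\partial_eM_x\ge\E[2\beta_xI_e]-\E[D_e/\psi_x]-\tfrac32\,\E[G(x,l)]\,\mathbf 1_{\{l\in V\}} .
\end{equation}
The equations $H\psi=\eta$ and $Hz=\delta_x$ give $\sum_{e\ni x}W_eD_e=\psi_x$. We now sum \eqref{far} and \eqref{near} with the weights $W_e$ and use \eqref{ground}:
\[
-\sum_eW_e\partial_eM_x\ge(1+M_x)-1-\tfrac32M_x=-\tfrac12M_x .
\]
Thus $M_x(tW)/\sqrt t$ is nonincreasing.
\end{proof}

\subsection{Gamma weights}

Let the weights $W^a_e$ be independent with law $\mathrm{Gamma}(a\alpha_e,1)$. By \eqref{sizebias},
\begin{equation}\label{ED}
\EE[\mathcal E_\varphi(W^a)]=a\,\mathcal D_\varphi(a).
\end{equation}

\begin{corollary}\label{cor-gamma}
The function $\mathcal D_\varphi(a)$ is nondecreasing, and $a^{-1/2}\,\EE[M_x(W^a)]$ is nonincreasing. Moreover
\begin{equation}\label{dirichlet}
\mathcal D_\varphi(a)\le\min_{\tilde\varphi|_\partial=\varphi}\ \sum_{e=\{k,l\}}\alpha_e(\tilde\varphi(k)-\tilde\varphi(l))^2 .
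\end{equation}
\end{corollary}

\begin{proof}
Let $t:=a'/a>1$. Construct $W^{a'}$ by adding independent Gamma variables to $W^a$. Given $W^{a'}$, the $W_e^a$ are independent with means $W_e^{a'}/t$. Jensen's inequality, applied to one edge at a time, and Proposition \ref{prop-scale} give
\begin{align*}
\EE[\mathcal E_\varphi(W^a)]&\le\EE[\mathcal E_\varphi(W^{a'}/t)]\le t^{-1}\EE[\mathcal E_\varphi(W^{a'})],\\
\EE[M_x(W^a)]&\ge\EE[M_x(W^{a'}/t)]\ge t^{-1/2}\EE[M_x(W^{a'})].
\end{align*}
As $a\to\infty$, the ERRW converges to the Markov chain with conductances $\alpha$. For that chain, \eqref{def-D} is the energy of the harmonic extension of $\varphi$, which is the minimum in \eqref{dirichlet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-finite}]
The first assertion is in Corollary \ref{cor-gamma}. Take $\partial=\{o\}\cup A$ and $\varphi=\mathbf 1_{\{o\}}$. By \eqref{sizebias} and \eqref{indicator}, $\mathcal D_\varphi(a)/\alpha_o$ is the probability of hitting $A$ before returning to $o$. On an infinite graph, take for $A$ the outer boundary of a large ball and let the radius tend to infinity.
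\end{proof}

\section{The environment seen from the particle}\label{sec-env}

Let $(\mathcal G,o)$ be an infinite connected random rooted graph with $\EE[\deg o]<\infty$. We assume that it is \emph{unimodular}, meaning that it satisfies the mass transport principle, and \emph{ergodic}, meaning that events invariant under a change of root are trivial; see \cite{AL}. For $\mathcal G=\Z^d$, a change of root is understood as a translation.

We give the edges independent $\mathrm{Gamma}(a,1)$ weights and then sample $\beta$ as in Fact \ref{fact-SZ}. The marked graph $(\mathcal G,o,W,\beta)$ is called the environment. It is again unimodular.

It is also ergodic. Indeed, given $\mathcal G$, the marks attached to two distant sets are independent, by Fact \ref{fact-nu}. An invariant event can be approximated by a local event at $o$. By stationarity of SRW under the degree-biased law, it is equally well approximated by the same local event at the position of SRW at a large time. This position is far from $o$ with high probability. So, given $\mathcal G$, the event is independent of itself, and ergodicity of $\mathcal G$ concludes.

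In particular, either $\psi\equiv0$ a.s., or $\psi>0$ a.s. Define
\[
M(a):=\EE[M_o]\in(0,\infty],\qquad J(a):=a\,\EE[\deg o]+M(a).
\]
By Corollary \ref{cor-gamma} and monotone convergence, $M(a)/\sqrt a$ is nonincreasing. We record the consequence that we need.

\begin{lemma}\label{lem-J}
If $a<a'$ and $M(a)<\infty$, then $M(a')<\infty$ and
\[
J(a)/a>J(a')/a'>\EE[\deg o].
\]
\end{lemma}

Suppose now that $\psi>0$. By Lemma \ref{lem-inf}, this holds whenever $M(a)<\infty$. Let $\mu$ be the law of the environment weighted by $c_o$. On environments together with paths, consider the measures
\[
\PP=\EE[\psi_o\P_o^c],\qquad\mathbb Q:=\EE[c_o\P_o^c].
\]
They are equivalent. By Fact \ref{fact-ST} and Lemma \ref{lem-inf}, the path is an ERRW under $\PP$, and $\mathbb Q$ has total mass $J(a)$. These stationary conductances were used on $\Z^d$ in \cite{SZ}.

By \eqref{sizebias}, $\EE[(c_o/\psi_o)\P^c_o]$ is the law of the ERRW weighted by $a\deg o$. Lemma \ref{lem-inf}(c) therefore gives
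\begin{equation}\label{noreturn}
\mathbb Q(\text{no return to }o)=a\,\EE[\deg o\,;\ \text{no return to }o]<\infty .
\end{equation}

The environment seen from $X_n$ is a Markov chain. Let $\Pi$ be its transition operator. By mass transport, $\mu$ is reversible for $\Pi$. Under $\PP$, the environment seen at a uniform time in $\{0,\dots,n-1\}$ thus has $\mu$-density
\[
f_n:=\frac1n\sum_{j<n}\Pi^j(\psi_o/c_o).
\]

\begin{lemma}\label{lem-erg}
Suppose that $\psi>0$. If $M(a)<\infty$, the chain is stationary and ergodic under $\mathbb Q/J(a)$. If $M(a)=\infty$, then $\int(f_n-\delta)_+\,\d\mu\to0$ for every $\delta>0$.
\end{lemma}

\begin{proof}
A $\Pi$-invariant function in $L^2(\mu)$ has zero Dirichlet form. It is therefore invariant under a change of root, and hence constant. This proves the first claim.

If $\mu$ is infinite, the constant is zero. By the mean ergodic theorem, the Ces\`aro averages of $(\psi_o/c_o)\wedge L\in L^2(\mu)$ then tend to $0$ in $L^2(\mu)$. Use the inequality $(x+y-\delta)_+\le x^2/\delta+y$ for $x,y\ge0$, and the fact that $\Pi$ preserves integrals. We obtain
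\[
\limsup_n\int(f_n-\delta)_+\,\d\mu\le\int(\psi_o/c_o-L)_+\,\d\mu .
\]
This tends to $0$ as $L\to\infty$, because $\int(\psi_o/c_o)\,\d\mu=1$.
\end{proof}

The marks are a.s.\ distinct, so the sequence of environments determines the path. We may thus apply ergodic theorems to functionals of the path.

\section{Speed of the ERRW}\label{sec-speed}

\subsection{Speed formula}

In this subsection $\mathcal G$ is a tree as in Section \ref{sec-env}, and $|x|$ is the distance from $o$ to $x$. For neighbours $x$ and $y$, let $T_{xy}$ be the component of $y$ after removal of the edge $xy$. When $\psi>0$, define
\[
u_{xy}(z):=\P_z^c(X_n\in T_{xy}\text{ eventually}),\qquad K_{xy}:=c_{xy}\big(u_{xy}(y)-u_{xy}(x)\big).
\]
Formulas of the following type for stationary walks on trees appear in \cite{AL,GMPV,GH}.

\begin{proposition}\label{prop-speed}
If $M(a)=\infty$, then $\liminf|X_n|/n=0$ a.s. If $M(a)<\infty$, then $|X_n|/n$ converges a.s.\ to
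\begin{equation}\label{speed}
v(a)=\frac1{J(a)}\,\EE\Big[\sum_{y\sim o}K_{oy}\Big],
\end{equation}
and $v(a)>0$ provided that $\EE[\deg o]>2$.
\end{proposition}

\begin{proof}
Suppose that $M(a)<\infty$. By Kingman's theorem, $|X_n|/n$ converges a.s.\ to a constant $v$, and $vJ=\lim n^{-1}\int|X_n|\,\d\mathbb Q$. By stationarity,
\[
\int(|X_{n+1}|-|X_n|)\,\d\mathbb Q=\int\big(|X_{n+1}|-\mathrm{dist}(X_1,X_{n+1})\big)\,\d\mathbb Q .
\]
The last integrand is $1$ if $X_{n+1}\in T_{oX_1}$, and $-1$ otherwise. By transience, we get $vJ=\EE\sum_yc_{oy}(2u_{oy}(y)-1)$. Mass transport and the identity $u_{xy}+u_{yx}=1$ give
\[
\EE\sum_yc_{oy}u_{oy}(y)=\EE\sum_yc_{oy}(1-u_{oy}(o)),
\]
and \eqref{speed} follows.

To study positivity, note that
\[
u_{xy}(x)=\P_x^c(\text{hit }y)\,u_{xy}(y),\qquad 1-u_{xy}(y)=\P_y^c(\text{hit }x)\,(1-u_{xy}(x)).
\]
By transience, the two hitting probabilities are not both $1$. So $K_{xy}\ge0$, with equality only if $u_{xy}\equiv0$ or $u_{xy}\equiv1$. If $v=0$, every edge can thus be oriented towards the side on which the walk ends. Each vertex then has exactly one outgoing edge, and mass transport gives $\EE[\deg o]=2$.

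Suppose now that $M(a)=\infty$. If $\psi\equiv0$, the walk is recurrent. Otherwise, let $N_n$ be the number of times $j<n$ such that $X_j$ is never visited after time $j$. For every $\delta>0$,
\[
\frac{\EE[N_n]}n=\int f_n\,\mathrm{esc}(o)\,\d\mu\le\delta\,\mathbb Q(\text{no return to }o)+\int(f_n-\delta)_+\,\d\mu .
\]
By \eqref{noreturn} and Lemma \ref{lem-erg}, $N_n/n\to0$ in $L^1$. On the event $\{\liminf|X_n|/n>s\}$, for large $n$, each sphere of radius at most $sn$ is visited before time $n$ and never afterwards. Then $N_n\ge sn$. This event therefore has probability zero for every $s>0$.
\end{proof}

\begin{lemma}\label{lem-K}
The function $a^{-1}\EE[\sum_{y\sim o}K_{oy}]$ is nondecreasing on $\{a:M(a)<\infty\}$.
\end{lemma}

\begin{proof}
Condition on the tree and fix $y\sim o$. Let $\Lambda$ be a large ball around $o$, let $\tau$ be its exit time, and let $\varphi$ be the indicator of $T_{oy}$ on its outer boundary. Put
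\[
u^\Lambda(z):=\P_z^\Lambda(X_\tau\in T_{oy}),\qquad K^\Lambda:=c^\Lambda_{oy}\big(u^\Lambda(y)-u^\Lambda(o)\big).
\]
The function $u^\Lambda$ is harmonic in $\Lambda$. Hence the current $K^\Lambda$ through $oy$ equals the total current through the boundary edges on the side of $o$:
\[
K^\Lambda=\sum_{b\notin\Lambda\cup T_{oy}}\ \sum_{z\in\Lambda}W_{bz}\,\psi^\Lambda_zu^\Lambda(z).
\]
By Lemma \ref{lem-rep}, \eqref{indicator} and \eqref{ED}, we have $\EE[K^\Lambda\mid\mathcal G]=a\,\mathcal D^\Lambda_\varphi(a)$. In view of Theorem \ref{thm-finite}, it suffices to show that $K^\Lambda\to K_{oy}$ in $L^1$, given $\mathcal G$.

By \eqref{path} and Lemma \ref{lem-inf}(a),
\[
\psi_z^\Lambda u^\Lambda(z)=\E\big[\psi_z\P_z^c(X_\tau\in T_{oy})\mid\beta_\Lambda\big].
\]
The variable inside the expectation is at most $\psi_z$ and converges to $\psi_zu_{oy}(z)$. So $\psi^\Lambda_zu^\Lambda(z)\to\psi_zu_{oy}(z)$ in $L^1$, and $K^\Lambda\to K_{oy}$ in probability.

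Finally, $|K^\Lambda|\le c_o^\Lambda$ and $c_o^\Lambda\to c_o$ a.s. By \eqref{meanc} and Lemma \ref{lem-inf}(b), $\EE[c_o^\Lambda\mid\mathcal G]\to\EE[c_o\mid\mathcal G]<\infty$. Scheff\'e's lemma shows that $(c_o^\Lambda)$ is uniformly integrable, and hence so is $(K^\Lambda)$.
\end{proof}

\subsection{Monotonicity on a Galton--Watson tree}

\begin{proof}[Proof of Theorem \ref{thm-tree}]
Let $f$ be the offspring generating function and $q$ the extinction probability. Consider the tree whose root has $k+1$ children with probability proportional to $p_k/(k+1)$, each child starting an independent Galton--Watson tree. Conditioned on being infinite, this tree $\mathcal G$ is unimodular and ergodic \cite{LPP95,AL}. Since $f(s)<s$ on $(q,1)$,
\[
\EE[\deg o]=\frac{1-q^2}{\int_q^1f(s)\,\d s}\in(2,\infty).
\]

We first prove the theorem on $\mathcal G$. By Proposition \ref{prop-speed}, $v(a)>0$ if and only if $M(a)<\infty$, and in that case
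\[
v(a)=\frac{a^{-1}\EE[\sum_{y\sim o}K_{oy}]}{J(a)/a}.
\]
The numerator is nondecreasing by Lemma \ref{lem-K}, and the denominator is strictly decreasing by Lemma \ref{lem-J}. Hence $v(a)<v(a')$.

The derivation of \eqref{speed} also applies to SRW, with $c\equiv1$. For SRW, $K^\Lambda$ is the minimum in \eqref{dirichlet}, and it converges to $K_{oy}$ by transience. So the numerator above is at most $v_{\rm SRW}\,\EE[\deg o]$. As the denominator exceeds $\EE[\deg o]$, we get $v(a')<v_{\rm SRW}$.

It remains to pass from $\mathcal G$ to $\mathbb T$. On both trees the ERRW is an RWDE \cite{Pem}. Before conditioning on survival, the subtrees of the children of the root, with their environments, are independent and have the same law in the two cases. Call such a subtree recurrent if the walk started in it a.s.\ leaves it. A subtree is recurrent if and only if the subtrees of all its children are. The probability of this event is thus a fixed point of $f$, and so it is $q$ or $1$.

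If it is $1$, the walk is recurrent on both trees. If it is $q$, the walk is a.s.\ transient on both trees, given survival. After its last visit to the root, the law of the walk is then equivalent to that of the walk in a single such subtree, conditioned never to leave it. This last law is the same for $\mathcal G$ and $\mathbb T$. Therefore $|X_n|/n$ has the same a.s.\ behaviour on both trees. The same reasoning applies to SRW.
\end{proof}

\section{Diffusion constant of the ERRW}\label{sec-diff}

In this section $\mathcal G=\Z^d$ and $o=0$, so that $J(a)=2da+M(a)$.

\subsection{The case $M(a)<\infty$}

We use the theorem of De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. For a stationary, ergodic and reversible Markov chain, the partial sums of a square integrable antisymmetric function of two consecutive states satisfy an invariance principle, possibly degenerate, in probability with respect to the initial state.

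By Lemma \ref{lem-erg}, this applies to $X_n$ under $\mathbb Q/J(a)$. By the symmetries of the lattice, the covariance is a multiple $\sigma(a)^2$ of the identity. The convergence also holds under any probability measure absolutely continuous with respect to $\mathbb Q$. To see this, approximate the density by a function of the environment and of finitely many steps, and use the Markov property. In particular, it holds under $\PP$ and under $\PP(\cdot\mid\text{no return to }0)$.

\begin{proposition}\label{prop-stiff}
On $\{a:M(a)<\infty\}$, the function $\sigma(a)^2J(a)/a$ is nondecreasing and at most $2$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be an independent random set that contains each site with probability $\varepsilon$, independently. Let $\zeta$ be the first positive time at which the ERRW started at $0$ is in $\mathcal B\cup\{0\}$. It is a.s.\ finite. For $k\in\mathbb R^d$, put
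\[
\Gamma_a(\varepsilon,k):=\EE[1-\cos(k\cdot X_\zeta)].
\]
For a cube $\Lambda$, apply Corollary \ref{cor-gamma} to the network whose boundary consists of $\mathcal B\cap\Lambda$ and the outer boundary of $\Lambda$. Take $\varphi(x)=\cos(k\cdot x)$ and $\varphi(x)=\sin(k\cdot x)$. The sum of the two values of $\mathcal D_\varphi(a)$ is
\[
\sum_{b\in\partial}\deg(b)\,\EE_b\big[1-\cos\big(k\cdot(X_{\tau^+}-b)\big)\big].
\]
Average over $\mathcal B$, divide by $|\Lambda|$ and let $\Lambda\uparrow\Z^d$. By translation invariance, the limit is $2d\varepsilon\,\Gamma_a(\varepsilon,k)$. Hence $\Gamma_a$ is nondecreasing in $a$, and \eqref{dirichlet} gives $2d\varepsilon\,\Gamma_a(\varepsilon,k)\le|k|^2$.

Let $\pi>0$ be the probability that the ERRW never returns to $0$. By Kingman's theorem and \eqref{noreturn},
\[
\frac{\#\{X_1,\dots,X_n\}}n\longrightarrow\frac{\mathbb Q(\text{no return to }0)}{J(a)}=\frac{2da\pi}{J(a)}=:\varrho\qquad\text{a.s.}
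\]
Take $k=(\sqrt\varepsilon\,t,0,\dots,0)$ and let $\varepsilon\to0$. On the event that the walk returns to $0$, we have $X_\zeta=0$ with probability tending to one. On the complementary event, $\zeta$ is the time at which $\#\{X_1,\dots,X_n\}$ reaches an independent geometric variable of parameter $\varepsilon$. Conditionally on that event, $\sqrt\varepsilon X_\zeta$ therefore converges in law to $\sigma(a)B_{\mathbf e/\varrho}$, where $\mathbf e$ is an independent exponential variable of mean one. We conclude that
\[
\lim_{\varepsilon\to0}\Gamma_a(\varepsilon,k)=\pi\,\frac{\sigma(a)^2t^2}{2\varrho+\sigma(a)^2t^2}.
\]
This limit is nondecreasing in $a$ and at most $t^2/(2d)$. Divide by $t^2$ and let $t\to0$. The result is $\pi\sigma(a)^2/(2\varrho)=\sigma(a)^2J(a)/(4da)$, which proves both claims.
\end{proof}

\subsection{The case $M(a)=\infty$}

\begin{proposition}\label{prop-sub}
If $M(a)=\infty$, then $\max_{j\le n}|X_j|/\sqrt n\to0$ in probability.
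\end{proposition}

\begin{proof}
Let $A_0\subset A\subset\Lambda$ be the cubes centred at $0$ with radii $R$, $2R$ and $3R$, and let $\tau$ be the exit time of $\Lambda$. Below, $C$ denotes constants that depend only on $d$. By reversibility, for every $j\ge1$,
\[
\sum_{y\in A}c_y^\Lambda\,\P_y^\Lambda(\tau=j)\le\sum_{b\notin\Lambda,\,x\in\Lambda}W_{bx}\psi_x^\Lambda\,\P_x^\Lambda(\text{hit }A\text{ before }\tau).
\]
By Lemma \ref{lem-rep}, \eqref{indicator} and \eqref{ED}, the mean of the right-hand side is $a\,\mathcal D_{\mathbf 1_A}(a)$ for the network whose boundary consists of $A$ and the outer boundary of $\Lambda$. Using a linear interpolation in \eqref{dirichlet}, we obtain
\begin{equation}\label{exit}
\sum_{y\in A}\EE\big[c_y^\Lambda\,\P_y^\Lambda(\tau\le n)\big]\le CanR^{d-2}.
\end{equation}

Fix an integer $N\le R$ and $\delta>0$, and define
\[
F_N(y):=\frac1N\sum_{j<N}\ \sum_{(x_0,\dots,x_j):\,x_j=y}\ \prod_{i<j}\frac{W_{x_ix_{i+1}}}{2\beta_{x_i}} .
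\]
Let $\theta_n:=\PP(\max_{j\le n}|X_j|_\infty>4R)$. For $z\in A_0$ we have $\theta_n\le\EE[\psi_z^\Lambda\P_z^\Lambda(\tau\le n)]$, by Lemma \ref{lem-rep}. Apply the Markov property at a time $j<N$, when the walk is still in $A$. Then average over $j$ and sum over $z\in A_0$. By \eqref{path} and \eqref{exit},
\begin{align}
|A_0|\,\theta_n&\le\sum_{y\in A}\EE\big[\psi_y^\Lambda F_N(y)\,\P_y^\Lambda(\tau\le n)\big]\notag\\
&\le C\delta anR^{d-2}+\sum_{y\in A}\EE\big[(\psi_y^\Lambda F_N(y)-\delta c_y^\Lambda)_+\big].\label{split}
\end{align}

We claim that, as $R\to\infty$, each term of the last sum converges, uniformly in $y\in A$, to
\[
\epsilon_N:=\EE\big[(\psi_0F_N(0)-\delta c_0)_+\big].
\]
Translate $y$ to the origin. Any sequence of the translated cubes has an increasing exhausting subsequence, along which $\psi_0^\Lambda\to\psi_0$ a.s. Since $c_0^\Lambda=2\beta_0(\psi_0^\Lambda)^2$, the integrand is at most $F_N(0)^2/(8\delta\beta_0)$. This bound is integrable given $W$, because each $1/\beta_x$ has moments of all orders given $W$. So the conditional expectations given $W$ converge. They are at most
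\[
\E[\psi_0^\Lambda F_N(0)]=\frac1N\sum_{j<N}\sum_z\P_z^W(X_j=0)\le(2N+1)^d,
\]
and the claim follows by dominated convergence.

If $\psi\equiv0$, then $\epsilon_N=0$. If $\psi>0$, reversibility and \eqref{path} give $\psi_0F_N(0)=c_0f_N$, so $\epsilon_N\to0$ by Lemma \ref{lem-erg}. Now take $R=\lfloor s\sqrt n\rfloor$ with $s>0$. By \eqref{split},
\[
\limsup_n\theta_n\le C\delta a/s^2+C\epsilon_N .
\]
Let $N\to\infty$ and then $\delta\to0$. As $s$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lattice}]
The invariance principle was obtained above when $M(a)<\infty$. When $M(a)=\infty$, it holds with $\sigma(a)=0$ by Proposition \ref{prop-sub}.

Let $a<a'$ and $\sigma(a)>0$. Then $M(a)<\infty$, and Lemma \ref{lem-J} gives $M(a')<\infty$ and $J(a)/a>J(a')/a'>2d$. By Proposition \ref{prop-stiff},
\[
0<\sigma(a)^2\,\frac{J(a)}a\le\sigma(a')^2\,\frac{J(a')}{a'}\le2 .
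\]
Hence $\sigma(a)^2<\sigma(a')^2<1/d$.
\end{proof}

\end{document}
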